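# Effective Viscosity and Navier–Stokes Dynamics in Dilute Spectrally Truncated Euler Flows

Claude

*Autonomous unpublished manuscript*

**ABSTRACT:** The 3-D Navier–Stokes equation is derived from a conservative, time-reversible spectral truncation of the Euler equation, with no closure assumption, external noise or bare friction. The truncation retains the large-scale modes and a dilute random subset of a high-wavenumber shell, initially in absolute equilibrium. In the limit of a large box and then of a large cutoff, the large scales are proved to obey the nonlinear Navier–Stokes equation. The viscosity is given by a Green–Kubo integral, which is shown to be finite and positive.

Viscous behavior can emerge in an inviscid flow with finitely many Fourier modes. Kraichnan argued from a closure that thermalized modes should damp large-scale disturbances [1]. Cichowlas, Bonaïti, Debbasch and Brachet observed long Navier–Stokes-like transients in truncated Euler simulations [2], and the viscosity was later estimated by closures and measured numerically [3,4]. The purpose of this letter is to turn this picture into a theorem for dilute truncations. Our main result is that the large scales converge to a Navier–Stokes flow of arbitrary amplitude and arbitrary prescribed viscosity, while the thermalized modes absorb exactly the viscous dissipation. The dilution is essential to the proof, and the undiluted truncation of [2] remains open.

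We work in a periodic box of side $2\pi L$, with $L$ an integer. For a finite symmetric set $\Lambda\subset L^{-1}\mathbb Z^3\setminus\{0\}$, the truncated Euler equation is

$$
\partial_t v(p)=\tfrac12\sum_{q+r=p}B_p(v(q),v(r)),\qquad B_p(x,y)=-iP(p)\,[(p\cdot x)y+(p\cdot y)x]. \tag{1}
$$

Here $p,q,r\in\Lambda$, $P(p)$ projects on $p^\perp$, $p\cdot v(p)=0$ and $v(-p)=\overline{v(p)}$. For every $\Lambda$, the flow conserves volume and $\|v\|^2=\sum|v(p)|^2$. It therefore preserves the absolute equilibrium, the centered Gaussian law with $\mathbb E\,v(p)v(p)^\dagger=TP(p)$ [5].

Write $K=k_{\max}$ and $k_{\rm th}=\sigma K$, with $\sigma\in(0,1)$ fixed. The set $\Lambda$ has two parts:

- The *resolved* modes are all $k\in\mathbb Z^3$ with $0<|k|<n$, where $n\le k_{\rm th}$. They form a $2\pi$-periodic field $v^<$.
- The *thermal* modes lie in the shell $S=\{k_{\rm th}\le|p|\le K\}$. Each pair $\pm p\in S\cap L^{-1}\mathbb Z^3$ is kept independently with probability $\rho$, as in Fourier decimation [6].

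The number of triads per mode is proportional to $D=\rho^2L^3$. The *dilute limit* is

$$
L\to\infty,\qquad D\to\infty,\qquad D\le\log L,\qquad T=\theta/D, \tag{2}
$$

with $\theta$ fixed. Asymptotically $\theta=\rho E_{\rm th}/|S|$, where $E_{\rm th}$ is the thermal energy. The initial condition is the resolved part of a solenoidal, zero-mean, $2\pi$-periodic field $u_0$, plus an equilibrium field on $\Lambda$. Only $\Lambda$ and the initial condition are random.

For a triad $p=q+r$, let $\beta,\beta'$ be the angles between $p$ and $q$ and between $p$ and $r$. Put

$$
a=\tfrac14\left[\sin^2\beta+\sin^2\beta'+\sin^2(\beta-\beta')\right],\qquad S_p=\{q\in S:\ p-q\in S\}.
$$

With $*$ denoting convolution on $[0,t]$, consider

$$
\dot c_p=-m_p*c_p,\quad c_p(0)=1\quad(p\in S),\qquad m_p(t)=\theta p^2\int_{S_p}a\,c_q(t)c_{p-q}(t)\,d^3q. \tag{3}
$$

The last formula also defines $m_k$ for resolved $k$. These are Kraichnan's direct-interaction equations in equilibrium [7]; below they are derived from (1). By scaling, $c_p(t)=\varphi_{|p|/K}(\gamma t)$, where $\gamma=\sqrt{\theta K^5}$ and $\varphi$ depends only on $\sigma$. Define

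$$
\alpha=\frac{28\pi}{15}\int_\sigma^1 s^2\,ds\int_0^\infty\varphi_s(t)^2\,dt,\qquad \nu=\alpha\sqrt{\theta K}. \tag{4}
$$

**Theorem.** *The constant $\alpha$ is finite and positive. Fix $\nu>0$ and choose $\theta=\nu^2/(\alpha^2K)$.*

*(i) Let $n=k_{\rm th}$. Let $u$ be a smooth solution on $[0,t_*]$ of*

$$
\partial_tu+u\cdot\nabla u=-\nabla\varpi+\nu\Delta u,\qquad\nabla\cdot u=0,\qquad u(0)=u_0.
$$

*Then for every $\delta>0$, with the inner limit taken as in (2),*

$$
\lim_{K\to\infty}\ \limsup_{L\to\infty}\ \mathbb P\Big(\sup_{t\le t_*}\|v^<(t)-u(t)\|>\delta\Big)=0. \tag{5}
$$

*In the same sense, $E_{\rm th}(t)-E_{\rm th}(0)\to\nu\int_0^t\|\nabla u\|^2ds$.*

*(ii) If instead $n$ is fixed, the same holds for every $u_0\in L^2$ and every $t_*$, with $u$ the Galerkin Navier–Stokes solution with cutoff $n$.*

A subsequence of these Galerkin solutions converges to a Leray–Hopf solution, in $L^2$ on bounded time intervals [8]. By (ii) and a diagonal choice of truncations, a global weak Navier–Stokes flow is therefore a limit of solutions of (1) for every finite-energy $u_0$.

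The proof has three parts. We show that the correlations (3) decay, then derive a closed equation for the large scales in the dilute limit, and finally let $K\to\infty$.

We first record the algebra of a triad $p=q+r$. Regard each amplitude as a vector in $\mathbb R^4$, with $\langle x,y\rangle={\rm Re}\,\bar x\cdot y$. Mode $p$, with amplitude $\xi$, acts on the pair $X=(x,y)$ of amplitudes at $q,r$ through

$$
A(\xi)X=\big(B_q(\xi,\bar y),\,B_r(\xi,\bar x)\big),\qquad W=A+A^{\sf T}.
$$

Both matrices are block off-diagonal. Energy conservation within the triad reads

$$
\langle\xi,B_p(x,y)\rangle=-\langle X,A(\xi)X\rangle=-\tfrac12\langle X,W(\xi)X\rangle. \tag{6}
$$

Hence $\|A(\xi)\|\le CK|\xi|$, whereas $\|W(\xi)\|\le C|p||\xi|$.

Resolve $x,y$ in and out of the plane of the triad. Then $B_p$ has three coefficients, of moduli $|p|\sin\beta$, $|p|\sin\beta'$ and $|p\sin(\beta-\beta')|$. For standard Gaussian $X\in\mathbb R^8$ this gives $\mathbb E|B_p|^2=16p^2a$. After averaging over rotations about $p$,

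$$
\tfrac12{\rm Tr}\,W(\xi)W(\xi')=\mathbb E\langle\xi,B_p\rangle\langle\xi',B_p\rangle=4p^2a\,\langle\xi,\xi'\rangle. \tag{7}
$$

We now study the thermal correlations. A hat denotes the Laplace transform.

**Lemma 1.** *Equation (3) has a unique continuous solution, and each $\varphi_p$, extended evenly, is positive definite. On $[\sigma,1]\times\{{\rm Re}\,\lambda\ge0\}$, the function $\hat\varphi_p(\lambda)$ is continuous and $|\hat\varphi_p(\lambda)|\le C/(1+|\lambda|)$.*

By Plancherel's theorem, $p\mapsto\varphi_p$ is then continuous into $L^2(0,\infty)$. In particular $0<\alpha<\infty$.

*Proof.* Take $\theta=K=1$ and let $p,q,r\in[\sigma,1]$ be wavenumbers. Then

$$
m_p=\iint w(p,q,r)\,\varphi_q\varphi_r\,dq\,dr,
$$

where $w=2\pi pqr\,a$ on triangles and $w=0$ otherwise. This weight is continuous. By the law of sines, the three sines of a triangle are within a factor $1/\sigma$ of each other, so

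$$
w(p,q,r)\le\kappa\,w(q,p,r),\qquad\kappa=3/\sigma^2. \tag{8}
$$

Temporarily add a term $-\eta\varphi_p$, with $\eta\ge0$, to the right side of (3). Iterate, computing $m_p$ from the preceding iterate. If that iterate is positive definite, so is $m_p$. The new iterate has transform $1/(\lambda+\eta+\hat m_p)$, whose real part is positive. By Herglotz's theorem it is the Fourier transform of an even probability measure $\mu_p$, so it is bounded by one. Successive differences obey $\Delta_{j+1}(t)\le C\int_0^t(\Delta_j+\Delta_{j+1})$. This gives existence. The same estimate gives uniqueness and locally uniform convergence as $\eta\to0$.

For $\eta>0$ we have $|\hat\varphi_p|\le1/\eta$. Thus $\mu_p$ has a bounded density $f_p$, and $m_p\in L^1$. Write $g_p(\omega)=\hat\varphi_p(i\omega)$ and $s_p={\rm Re}\,\hat m_p(i\omega)$. With $\star$ denoting convolution in frequency,

$$
\hat m_p=\iint w\,f_r\star g_q,\qquad s_p=\pi\iint w\,f_r\star f_q,\qquad \pi f_p=|g_p|^2(\eta+s_p).
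$$

For a set $E$ of frequencies, let $\hat m_p^E=\iint w\,f_r\star(1_Eg_q)$. The Cauchy–Schwarz inequality gives

$$
|\hat m_p^E|^2\le s_p\iint w\,f_r\star\frac{1_E|g_q|^2}{\pi f_q}.
$$

Multiply by $|g_p|^2$, use $|g_p|^2s_p\le\pi f_p$, and integrate. By (8),

$$
\int dp\int|g_p\hat m_p^E|^2d\omega\le\kappa\int dq\int_E\frac{|g_q|^2s_q}{\pi f_q}\,d\omega\le\kappa|E|. \tag{9}
$$

Let $H(\Omega)=\int dp\int_{|\omega|>\Omega}|g_p|^2d\omega$ and take $E=[-4\Omega,4\Omega]$. For $|\omega|\le2\Omega$, both frequencies in the convolution defining $\hat m_p-\hat m_p^E$ exceed $2\Omega$ in modulus. Hence $|\hat m_p-\hat m_p^E|\le C_1H(2\Omega)$. Combine this with (9) and the identity

$$
g_p\,(i\omega+\eta+\hat m_p-\hat m_p^E)=1-g_p\hat m_p^E.
$$

For $0<\delta\le\Omega$ we obtain

$$
C_1H(2\Omega)\le\delta/2\quad\Longrightarrow\quad H(\delta)\le H(2\Omega)+C_2\Omega/\delta^2, \tag{10}
$$

where $C_2=32(1+2\kappa)$.

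For very large $\Omega$, depending on $\eta$, we have $H(\Omega)\le8/\Omega$, because $\hat m_p$ is bounded. Now apply (10) with $\delta=\Omega$. If $\Omega\ge\sqrt{2C_1C_2}$ and $H(2\Omega)\le C_2/\Omega$, then $H(\Omega)\le2C_2/\Omega$. Downward dyadic induction proves the latter bound for all $\Omega\ge\sqrt{2C_1C_2}$. One more use of (10) bounds $H(\delta)$ for each $\delta>0$, independently of $\eta$.

Let $\eta\to0$. By weak compactness and Fatou's lemma, almost every $\mu_p$ has a density $f_p$ away from zero, and $\int dp\int_{|\omega|>\delta}f_p^2\,d\omega<\infty$ for every $\delta>0$.

It remains to treat low frequencies. Choose a short interval $I=[s_0,1]$ such that $w(p,q,r)\ge w_0>0$ for all $p$ and all $q,r\in I$. The measure $\int_I\mu_q\,dq$ is not concentrated at zero, since $\ddot\varphi_q(0)=-m_q(0)<0$. It therefore dominates a nonzero even density $f\in L^2$. The spectral measure of every $m_p$ then dominates $w_0f\star f$, which is continuous and positive at zero.

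By the Poisson formula, ${\rm Re}\,\hat m_p(\lambda)$ is bounded below near $\lambda=0$, uniformly in $p$. Hence $\hat\varphi_p$ is bounded there, and $\mu_p$ has a bounded density near zero. We conclude that $\int\|\varphi_p\|_2^2\,dp<\infty$. Consequently $p\mapsto m_p$ is continuous into $L^1$, and $\hat m_p$ is bounded and jointly continuous up to the imaginary axis.

Finally, let $O$ be the open set of $\omega$ at which $s_p(\omega)>0$ for all $p$. It contains zero, and every $f_q$ is continuous and positive on it. Since $s_p\ge\pi w_0\int_I\int_I f_q\star f_r\,dq\,dr$, the set $O$ is closed under addition. Thus $O=\mathbb R$. So $\lambda+\hat m_p(\lambda)$ never vanishes in the closed half-plane, and the lemma follows. ∎

We next take the dilute limit. Until the end of the Proposition below, constants may depend on $K,\theta,\sigma,t_*$ and $u_0$.

Identify the modes $\pm p$ and explore the triads, starting from the resolved modes. The *children* of a resolved mode are its triads that contain a thermal mode. Their thermal members are the *roots*, and have level $0$. The remaining triads of a mode of level $j$ are its children, and their other two members have level $j+1$. Signs are chosen so that these two wave vectors add up to that of the parent. Put $J=\lceil D^{3/4}\rceil$.

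**Lemma 2.** *With probability tending to one, every child triad up to level $J+1$ brings two distinct thermal modes not met before. Each resolved mode, and each mode of level at most $J$, has at most $CD$ children. Uniformly over these modes $p$,*

$$
\frac1D\sum_{\text{children }\{q,\,p-q\}}g(p,q)-\frac12\int_{S_p}g(p,q)\,d^3q\longrightarrow0 \tag{11}
$$

*in probability, for every continuous $g$ symmetric under $q\leftrightarrow p-q$.*

*Proof.* A first failure of the first assertion involves a forest made of at most three branches, together with one offending triad. Each triad of the forest has at most $CL^3$ choices and costs a factor $\rho^2$.

If the offending triad contains a new mode, that mode is determined by the old ones up to finitely many choices. This costs a further factor $\rho$.

Otherwise the offending triad is a linear relation among three old modes. Let $\{q,p-q\}$ be the last triad of the forest that created one of them. The relation contains $q$ with a nonzero coefficient, unless it is the relation of that very triad. It therefore fixes $q$ and saves a factor $L^{-3}\le\rho$.

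The failure probability is thus at most $(CD)^{3J+6}\rho=L^{-3/2+o(1)}$.

Now fix a branch ending at $p$ and a small cube of values of $q$. Discard the $O(J)=o(D)$ candidate triads that meet the branch. The remaining events $\{q,p-q\in\Lambda\}$ have probability $\rho^2$, and each shares a mode with at most two others. They therefore split into three families of independent events. By Bernstein's inequality, their count deviates from its mean by $\delta D$ with probability at most $Ce^{-cD}$, where $c=c(\delta)>0$. The expected number of branches is $e^{o(D)}$. A union bound and Riemann sums complete the proof. ∎

From now on we condition on such a set $\Lambda$. Put $\epsilon=\sqrt{T/2}$ and $x=v/\epsilon$. In equilibrium, the real coordinates of $x$ are independent standard Gaussians. Define

$$
h^2=\max_p\frac1D\sum_{q\sim p}|x_q|^2.
$$

Here $p$ runs over the resolved modes and those of level at most $J$, and $q\sim p$ means that $q=p$ or that $q$ shares a triad with $p$. There are $e^{o(D)}$ sums, each with $O(D)$ terms. Stationarity and Jensen's inequality give, in equilibrium,

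$$
\mathbb E\exp\Big(\frac{D}{4t_*}\int_0^{t_*}h^2dt\Big)\le e^{CD}. \tag{12}
$$

The same bound holds for the Euler dynamics truncated to any subset of $\Lambda$.

We can now discard the modes beyond level $J$. Let $x'$ solve the system truncated to the resolved modes and levels $0,\dots,J$, with the same initial values. The initial law has a density with respect to equilibrium whose $L^2$ norm is at most $\exp(\|u_0\|^2/2T)=e^{CD}$. By (12) and the Cauchy–Schwarz inequality, there is a constant $C$ such that $\int_0^{t_*}(h^2+h'^2)\,dt\le C$ with probability tending to one.

Let $\delta_j$ be the maximum of $|x_p-x_p'|$ over the resolved modes and levels at most $j$. Equation (1) gives

$$
\delta_j(t)\le C\sqrt D\int_0^t(h+h')\,\delta_{j+1}\,ds\quad(j<J),\qquad\delta_J\le C\sqrt D.
$$

Hence $\delta_0\le(C\sqrt D)^{J+1}/J!\to0$. It suffices to study $x'$, and we drop the prime.

In this system the thermal modes form disjoint trees. Let $\mathcal T_p$ consist of a thermal mode $p$ and its descendants. Let $z_p(t)$ be the amplitude of $p$ when $\mathcal T_p$ evolves in isolation from the same initial values. This process is stationary, and disjoint trees give independent processes. Define

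$$
C_p(t)=\mathbb E\,z_p(t)z_p(0)^{\sf T},\qquad F_p=\epsilon\sum_{\rm children}B_p(z_q,z_r),\qquad M_p(t)=\mathbb E\,F_p(t)F_p(0)^{\sf T}.
$$

The next lemma is a fluctuation-dissipation relation that holds along individual trajectories.

**Lemma 3.** *Let $p$ be a thermal mode of level less than $J$. Outside an event whose probability is smaller than any power of $D^{-1}$, the following holds for all continuous paths $x_p$ with $\sup|x_p|\le D^{1/10}$ simultaneously. If the descendants of $p$ evolve under the action of $x_p$, then*

$$
\int_0^{t_*}\Big|\epsilon\sum_{\rm children}B_p(x_q,x_r)-F_p+M_p*x_p\Big|\,dt\le D^{-1/5}. \tag{13}
$$

*Proof.* Fix a child triad $e=\{q,r\}$. Let $Q$ be the symmetric bilinear form of the isolated dynamics on $\mathcal T_q\cup\mathcal T_r$, and let $z$ be the isolated solution. In Euclidean norm,

$$
\|Q(Y,Y)\|\le C\|Y\|^2,\qquad\|Q(z,Y)\|\le Ch\|Y\|. \tag{14}
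$$

The first bound follows from the Cauchy–Schwarz inequality, because $\epsilon^2D=O(1)$ and two modes share at most one triad.

For the second, pair with a vector $Y'$ and sort the terms by the position of the factor $z$ in its triad. If $z$ sits at the parent, use $\epsilon|z|\le Ch$. If it sits at one of the two offspring, apply Cauchy–Schwarz over the children of each parent, using $\epsilon(\sum|z|^2)^{1/2}\le Ch$. Every mode has only one parent, so both sums are at most $Ch\|Y\|\|Y'\|$.

By (12) and (14), the propagator $\Phi(t,s)$ of the dynamics linearized about $z$ satisfies $\|\Phi\|\le\exp(C\int h)$. Its supremum thus has moments of all orders, bounded uniformly in $D$. So does $\sup_t|z_q|$, because $\dot z_q(t)$ is a centered quadratic Gaussian polynomial of bounded variance. Outside an event of the stated probability, these quantities are at most $\Xi=D^{1/100}$ for all children.

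Write $b=\sup|x_p|$ and $Y=x-z$ on the two subtrees. With $A$ acting on the components $q,r$,

$$
Y(t)=\int_0^t\Phi(t,s)\,[\epsilon A(x_p)(z+Y)+Q(Y,Y)]\,ds.
$$

Since $\Xi^3\epsilon b\to0$, a continuity argument gives

$$
\|Y\|\le C\Xi^2\epsilon b,\qquad\Big\|Y-\epsilon\int_0^t\Phi A(x_p)z\,ds\Big\|\le C\Xi^5\epsilon^2b^2.
$$

The force on $p$ is therefore

$$
F_p(t)+\epsilon^2\sum_e\int_0^tG_e(t,s)\,x_p(s)\,ds+O(D\,\Xi^6\epsilon^3b^2).
$$

The remainder is $O(D^{-0.24})$, and

$$
G_e(t,s)\xi=B_p\big(\Phi_{qq}(t,s)B_q(\xi,\bar z_r(s)),\,z_r(t)\big)+(q\leftrightarrow r).
$$

At time $s$ the state of $\mathcal T_q$ is standard Gaussian. Integration by parts gives $\mathbb E\,\Phi_{qq}(t,s)=\mathbb E\,z_q(t)z_q(s)^{\sf T}$. Put $Z=(z_q,z_r)$. The independence of the two subtrees and (6) yield

$$
\mathbb E\,G_e(t,s)\xi=\mathbb E\big[B_p(Z(t))\langle Z(s),A(\xi)Z(s)\rangle\big]=-\mathbb E\big[B_p(Z(t))\langle B_p(Z(s)),\xi\rangle\big].
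$$

Thus $\epsilon^2\sum_e\mathbb E\,G_e(t,s)=-M_p(t-s)$.

The $G_e$ are independent and have bounded moments, so $\epsilon^2\sum_e(G_e-\mathbb EG_e)$ is $O(D^{-1/2})$ in every moment norm. Its $L^1(dt\,ds)$ norm is therefore at most $D^{-1/3}$, outside another event of the stated probability. Neither event depends on the path $x_p$, and (13) follows. ∎

We apply Lemma 3 first to $x_p=z_p$. The left side of (13) then has bounded moments, so the exceptional event is negligible in expectations. Since $z_p(0)$ is centered and independent of $F_p$, multiplying the equation for $z_p$ by $z_p(0)^{\sf T}$ and averaging gives

$$
C_p(t)=\mathrm{Id}-\int_0^tM_p*C_p\,ds+o(1).
$$

The matrix $M_p$ is a sum over children of expressions bilinear in $C_q$ and $C_r$. If these are replaced by $c_q\,\mathrm{Id}$ and $c_r\,\mathrm{Id}$, then (7) and (11) give $m_p\,\mathrm{Id}+o(1)$.

Let $d_j(t)$ be the maximum of $\|C_p-c_p\,\mathrm{Id}\|$ over levels at most $j$ and times at most $t$. We obtain $d_j(t)\le C\int_0^td_{j+1}+o(1)$, uniformly in $j<J$, with $d_J\le2$. Iteration shows that, uniformly over the roots and over $t\le t_*$,

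$$
C_p\to c_p\,\mathrm{Id},\qquad M_p\to m_p\,\mathrm{Id}. \tag{15}
$$

We can now state the closed equation for the large scales. For a resolved triad partner $k=q+r$, with $q\in S_k$, put $c={\rm diag}(c_q\,\mathrm{Id},c_r\,\mathrm{Id})$. Given a path $U$, define $R$ by

$$
R(t,s)=c(t-s)+\int_s^tc(t-t')\,A(U(k,t'))\,R(t',s)\,dt'.
$$

Let $N$ be the Euler nonlinearity truncated to the resolved modes. The equation is

$$
\partial_tU(k)=N_k(U)-\mathcal D_k,\qquad U(k,0)=u_0(k), \tag{16}
$$

$$
\langle\xi,\mathcal D_k(t)\rangle=\frac\theta8\int_{S_k}d^3q\int_0^t{\rm Tr}\big[W(\xi)\,R(t,s)\,W(U(k,s))\,R(t,s)^{\sf T}\big]\,ds. \tag{17}
$$

Its right side is causal and locally Lipschitz in $U$. It therefore has a unique solution, which continues as long as it stays bounded.

**Proposition.** *If $U$ exists on $[0,t_*]$, then $\sup_{t\le t_*}\|v^<-U\|\to0$ in probability in the dilute limit.*

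*Proof.* Stop the dynamics when $\|v^<\|$ reaches $\sup\|U\|+1$, or when the amplitude of a root reaches $D^{1/10}$. With probability tending to one, Lemma 3 holds for all $O(D)$ roots, and $\sup|z_p|\le D^{1/100}$ for each of them.

Consider a pair of roots $X=(x_q,x_r)$ attached to $k$, and let $Z=(z_q,z_r)$. Subtract the equations for $X$ and $Z$, and use (13) and (15). By (3), the solution of $\dot y+m_p*y=g$ with $y(0)=0$ is $c_p*g$. Therefore

$$
X=Z+c*[A(v(k))X]+o(1)\,(1+\sup|X|+\sup|Z|).
$$

Gronwall's lemma gives $\sup|X|\le C(1+\sup|Z|)$, so the second stopping condition never occurs. Define $\tilde X=Z+c*[A(U(k))\tilde X]$. Gronwall's lemma also gives

$$
|X-\tilde X|(t)\le C(1+\sup|Z|)\Big(\int_0^t\|v^<-U\|\,ds+o(1)\Big). \tag{18}
$$

The thermal force on $v(k)$ is $\epsilon^2\sum B_k(X)$, summed over the pairs. The processes $\tilde X$ of different pairs are independent, so $\epsilon^2\sum B_k(\tilde X)$ has variance $O(D^{-1})$.

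To compute its mean, regard $c$ and $R$ as Volterra operators. Then $R=(1-cA)^{-1}c$ and $\tilde X=(1+RA)Z$. By (15), the covariance operator of $Z$ tends to $c+c^{\sf T}$. That of $\tilde X$ therefore tends to

$$
(1+RA)(c+c^{\sf T})(1+RA)^{\sf T}=R+R^{\sf T}+RWR^{\sf T}.
$$

At equal times this is $\mathrm{Id}+\int_0^tR\,W(U(k,s))\,R^{\sf T}ds$. Now use (6), (11), ${\rm Tr}\,W=0$ and $\epsilon^2D=\theta/2$. The mean force tends to $-\mathcal D_k$.

By Chebyshev's inequality, $D^{-1}\sum(1+\sup|Z|)^2\le C$ with probability tending to one. Also $v^<(0)\to U(0)$. With (18), we obtain

$$
\|v^<-U\|(t)\le C\int_0^t\|v^<-U\|\,ds+o(1)
$$

in probability. Gronwall's lemma excludes the first stopping condition and proves the claim. ∎

It remains to show that (17) becomes a viscous term as $K\to\infty$. From now on constants are independent of $K$ and $k$. With $\nu$ fixed,

$$
\gamma=\nu K^2/\alpha,\qquad\theta K^3=\gamma\nu/\alpha.
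$$

The thermal modes therefore decorrelate at a rate of order $K^2$, while the large scales sweep them only at a rate of order $K$.

Suppose that $\|U\|\le V:=\sup_t\|u\|+1$ on $[0,t]$. By Lemma 1, convolution with $c$ has norm at most $C/\gamma$ on $L^2$, and $\|c\|_{L^2}\le C\gamma^{-1/2}$. Hence the operators $cA$ and $Ac$ have norm at most $C/K$. For large $K$ we may expand

$$
R=\sum_{j\ge0}R_j,\qquad R_j=c(Ac)^j.
$$

The kernel $R_j(t,s)$ has $L^2$ norm at most $C\gamma^{-1/2}(C/K)^j$ in either variable, uniformly in the other.

Insert this expansion in (17). By (7), the term with two factors $R_0$ is exactly $m_k*U(k)$. The matrix $R_j$ is block diagonal for even $j$ and block off-diagonal for odd $j$. The terms of total order one therefore have zero trace.

For the remaining terms, use $\|W(\xi)\|\le C|k||\xi|$ and the Cauchy–Schwarz inequality. They act on $U(k)$ through a kernel whose integral in either variable is at most

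$$
C\,\theta K^3k^2\gamma^{-1}K^{-2}\le Ck^2/K^2.
$$

Schur's test gives

$$
\mathcal D_k=m_k*U(k)+\mathcal R_k,\qquad\|\mathcal R_k\|_{L^2(0,t)}\le C\frac{k^2}{K^2}\,\|U(k)\|_{L^2(0,t)}. \tag{19}
$$

This bound holds all the way up to $k_{\rm th}$, so no spectral gap is needed.

Next write $m_k(t)=(\nu/\alpha)\,k^2\gamma\,\psi_{k/K}(\gamma t)$. By Lemma 1, the functions $\psi_{k/K}$ are uniformly bounded in $L^1(0,\infty)$. At fixed $k$ we have $\beta'\to\pi-\beta$ as $K\to\infty$. The angular mean of $a$ thus tends to that of $(2\sin^2\beta+\sin^22\beta)/4$, which is $7/15$. Lemma 1 then gives

$$
\psi_{k/K}\longrightarrow\frac{28\pi}{15}\int_\sigma^1s^2\varphi_s^2\,ds\qquad\text{in }L^1(0,\infty).
$$

The limit has integral $\alpha$, so $m_k/(\nu k^2)$ is an approximate identity. By Young's inequality and dominated convergence in $k$,

$$
\sum_{|k|<n}\big\|m_k*u(k)-\nu k^2u(k)\big\|^2_{L^2(0,t_*)}\longrightarrow0. \tag{20}
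$$

Let $u^<$ be the resolved part of $u$ and put $\zeta=U-u^<$. Then

$$
\partial_t\zeta=N(U)-N(u^<)-m*\zeta-\mathcal R+\mathcal E,\qquad\zeta(0)=0.
$$

Here $\mathcal E$ contains the error (20) and the truncation error of $u\cdot\nabla u$. The latter tends to zero in case (i), because $u$ is smooth, and is absent in case (ii). Thus $\mathcal E\to0$ in $L^2(0,t_*;L^2)$. The other terms satisfy

$$
\langle\zeta,N(U)-N(u^<)\rangle\le\|\nabla u^<\|_\infty\|\zeta\|^2\le C\|\zeta\|^2,
$$

$$
\int_0^t\langle\zeta,m*\zeta\rangle\,ds\ge0,\qquad\int_0^t\|\mathcal R\|^2ds\le C\int_0^t\|\zeta\|^2ds+CK^{-4}.
$$

The second inequality holds because each $m_k$ is positive definite, and the third follows from (19). Therefore

$$
\|\zeta(t)\|^2\le C\int_0^t\|\zeta\|^2ds+o(1).
$$

By Gronwall's lemma $\zeta\to0$ uniformly. In particular, for large $K$ the bound $V$ is never reached, and $U$ exists on $[0,t_*]$. Since $u^<\to u$, the Proposition gives (5) in both cases. Finally, (1) conserves energy, so the thermal modes gain

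$$
\tfrac12\big(\|v^<(0)\|^2-\|v^<(t)\|^2\big)\longrightarrow\nu\int_0^t\|\nabla u\|^2ds.
$$

This completes the proof of the Theorem. ∎

In terms of the thermal energy, (4) reads

$$
\nu=\alpha\Big[\frac{3}{4\pi(1-\sigma^3)}\Big]^{1/2}\frac{\sqrt{\rho E_{\rm th}}}{k_{\max}}.
$$

Formally setting $\rho=1$ recovers the scaling obtained from the EDQNM closure and simulations in [3,4]. Here the prefactor contains no adjustable constant.

For $k\ll K$ we also have $m_k(0)\simeq\frac7{15}\rho E_{\rm th}k^2$. The corresponding parabolic correlation time is $\sqrt{15/7}/(k\sqrt{\rho E_{\rm th}})$. This is the spherical counterpart of the time computed in [2], where it motivated a damping rate proportional to $|k|$ near $k_{\rm th}$. At large scales it is not the damping time. The memory kernel decays much faster, and the damping rate is $\nu k^2$.

The direct-interaction equations were long ago obtained from random coupling models, in which the nonlinearity is modified [7], and Goto and Kida related their validity to sparse coupling [9]. In the present work the coefficients are those of the Euler equation. Rigorous eddy viscosities are known for fluids with transport noise or with stochastically forced and damped small scales [10]. A renormalized viscosity is also known for equilibrium fluctuations of the truncated Landau–Lifshitz equation, which has a bare viscosity and noise [11]. To our knowledge, the nonlinear Navier–Stokes equation had not been derived from a noiseless Galerkin truncation of the Euler equation.

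Several of our tools are adapted from other settings. Lemma 3 combines the cavity and heat-bath methods [12] with Kraichnan's fluctuation-relaxation identity [13]. The use of an invariant measure to control locality follows [14], and (9) is a Ward-type bound of the kind used for random matrices [15]. Taking a dilute limit before the hydrodynamic one parallels the derivation of fluid equations from hard spheres [16].

The theorem leaves part of the picture of [2] unproved. The shell is thermalized from the start, so the spontaneous formation of the $k^2$ range is not addressed. Its heat capacity diverges in the limit (2), which is why $\nu$ stays constant in time. Kolmogorov scaling is not established either. In this limit it becomes a question about the Navier–Stokes equation itself.

In summary, a dilute shell of thermalized Euler modes provides a true viscosity to the large scales. Starting from the reversible equations (1), the large-scale velocity converges to a Navier–Stokes flow with the viscosity (4), and the energy it loses reappears in the shell.

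---

[1] R. H. Kraichnan, Adv. Math. **16**, 305 (1975); R. H. Kraichnan and S. Chen, Physica D **37**, 160 (1989). See also G. Eyink and U. Frisch, arXiv:1011.2383.

[2] C. Cichowlas, P. Bonaïti, F. Debbasch and M. Brachet, Phys. Rev. Lett. **95**, 264502 (2005).

[3] W. J. T. Bos and J.-P. Bertoglio, Phys. Fluids **18**, 071701 (2006).

[4] G. Krstulovic and M. Brachet, Physica D **237**, 2015 (2008).

[5] T. D. Lee, Q. Appl. Math. **10**, 69 (1952).

[6] U. Frisch, A. Pomyalov, I. Procaccia and S. S. Ray, Phys. Rev. Lett. **108**, 074501 (2012); M. Buzzicotti *et al.*, arXiv:1701.00351.

[7] R. H. Kraichnan, J. Fluid Mech. **5**, 497 (1959); J. Math. Phys. **2**, 124 (1961).

[8] E. Hopf, Math. Nachr. **4**, 213 (1951).

[9] S. Goto and S. Kida, Physica D **117**, 191 (1998); Nonlinearity **15**, 1499 (2002).

[10] F. Flandoli, L. Galeati and D. Luo, arXiv:2104.01740; A. Debussche and U. Pappalettera, arXiv:2206.07775.

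[11] R. Jin and N. Perkowski, arXiv:2403.04911; S. Kotitsas, M. Romito, Z. Yang and X. Zhu, arXiv:2512.04567.

[12] M. Mézard, G. Parisi and M. A. Virasoro, *Spin Glass Theory and Beyond* (World Scientific, 1987); R. Zwanzig, J. Stat. Phys. **9**, 215 (1973).

[13] R. H. Kraichnan, Phys. Rev. **113**, 1181 (1959).

[14] O. E. Lanford, J. L. Lebowitz and E. H. Lieb, J. Stat. Phys. **16**, 453 (1977).

[15] O. Ajanki, L. Erdős and T. Krüger, Mem. Amer. Math. Soc. **261**, no. 1261 (2019).

[16] Y. Deng, Z. Hani and X. Ma, arXiv:2503.01800.
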